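# The homeomorphism problem for hyperbolic 3-manifolds is in NP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that two triangulations of the same finite-volume hyperbolic 3-manifold admit a polynomial-size certificate that they represent the same manifold. Hence the homeomorphism problem for these manifolds, and the equivalence problem for hyperbolic links, lie in NP. The proof makes the 1-skeleton of a geometric triangulation of the thick part simplicial in a polynomial-size refinement of any given triangulation.

## 1. Introduction

Input manifolds are compact, connected, orientable and triangulated. Call such a manifold *hyperbolic* if its interior has a complete hyperbolic metric of finite volume.

**Theorem 1.** There is a polynomial-time algorithm, whose input is two triangulated 3-manifolds M, M′ and a certificate, with the following properties.

- If it accepts, then M and M′ are homeomorphic.
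- If M and M′ are homeomorphic and hyperbolic, then it accepts some certificate whose size is polynomial in the number of tetrahedra.

**Corollary 2.** The same holds for isotopy of links in S³ given by diagrams. If at least one of the two inputs is hyperbolic, both problems can be decided in polynomial space and in time 2^{poly(n)}, where n is the input size.

The polynomials do not depend on the manifold or link. Hyperbolicity is a promise, as in [Scu]. We do not certify it, and we do not claim that non-hyperbolic pairs have certificates.

**Previous results.** The complexity of these problems is a central open question; see [L1, Problem 1] and [L2, §3].

- Kuperberg [K] showed that homeomorphism of closed oriented 3-manifolds is decidable in time bounded by a tower of exponentials of fixed height.
- For closed hyperbolic manifolds, the best bound I know is Scull's 2^{2^{n^{O(n)}}} [Scu].
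- Lackenby [L3] recently showed that recognising each *fixed* link type is in NP, with a polynomial that depends on the link.
- NP certificates are known for S³ [I, Sch], for elliptic manifolds [LS], and for Seifert fibered spaces with boundary [J2]. Alternating diagrams can be compared in polynomial time [HT].

Baroni and Lackenby have announced that the different problem of deciding *whether* a knot is hyperbolic lies in NP; see [BS].

**Method.** Jackson [J1], building on [L4, LS], makes the singular fibres of multiplicity greater than two in a Seifert fibered space with boundary simplicial in a controlled refinement of an arbitrary triangulation. The surfaces that locate the fibres may be huge. But most of their pieces are parallel discs, which can be discarded.

We apply this idea to a graph that determines a hyperbolic manifold. Let G be a bounded-geometry triangulation of the thick part of M (see §6), with 1-skeleton Γ and 2-skeleton G². For a simplicial triangulation T of M, let T⁺ be the cell structure on M obtained by adding a collar of prisms along ∂M.

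**Theorem 3.** Let M be hyperbolic, and let T have n tetrahedra. After moving G by a homeomorphism of (M, ∂M) homotopic to the identity, there is a triangulation of M with n^{O(1)} tetrahedra in which the following are subcomplexes: every cell of T⁺, the graph Γ, and a neighbourhood of Γ in G².

In general there are no essential surfaces with which to locate Γ. Instead we pull the 1-skeleton of T tight in its isotopy class. We show that its complement is then negatively curved in a suitable sense, so the faces of T can be *embedded* with bounded area. This step draws on minimal carrier graphs [W], shrinkwrapping [CG, So], and ramifications of polyhedral spaces [PP].

## 2. Conventions and quoted results

Objects are piecewise smooth unless stated otherwise. The letter C and the notation O(·) refer to universal constants. After two barycentric subdivisions, T is simplicial.

**(R) Reshetnyak majorization** [AKP]. Let γ be a closed rectifiable curve in a CAT(κ) space, of length less than 2π if κ = 1. There is a 1-Lipschitz map from a convex region of the model plane whose boundary traces γ by arclength.

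We also use the following elementary fact. A closed curve of length ℓ < 2π in S² lies within ℓ/4 of the midpoint of the segment joining two points that halve it.

**(LT) Loop theorem with length.** Let γ be a generic loop in a subsurface S of the boundary of a 3-manifold. Suppose γ is essential in S but null-homotopic in the manifold. Then there is an embedded disc whose boundary is essential in S and has length at most length(γ) + ε.

The length bound comes from the usual tower proof [H, §3.1]. At the top of the tower the lifted loop lies on a sphere, and one takes a simple subloop whose projection is essential. Each cut-and-paste on the way down uses each arc of the loop at most once.

**(MY) Meeks–Yau** [MY]. In a compact Riemannian 3-manifold with convex boundary, disjoint null-homotopic simple closed curves in the boundary bound disjoint properly embedded least-area discs.

Any metric is a C⁰ limit of metrics with convex boundary, by a conformal change near the boundary. So for any metric there are disjoint embedded discs whose areas are within ε of the infima over Lipschitz discs.

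**(B) Besicovitch** [BBI, §5.6]. A Riemannian disc whose boundary is divided into four arcs has area at least the product of the two distances between opposite arcs.

The last two statements extend to positive semidefinite metrics, by adding a small multiple of a definite metric.

**(BH) Complexes of groups** [BH, III.C.4.17]. Consider a complex of groups over a finite connected piecewise hyperbolic complex. Suppose its local developments have curvature at most −1. Then its local groups inject into its fundamental group, and its simply connected development is CAT(−1).

## 3. Pulling the 1-skeleton tight

Identify M ∪ (∂M × [0,∞)) with the complete hyperbolic manifold (X, g). Its cells are the simplices of T and the products σ × [0,∞) for σ ⊂ ∂M. The 1-skeleton consists of compact edges and k ≥ 0 rays.

Fix disjoint cusp neighbourhoods. The *height* b is zero outside them, and inside them it is the distance to their boundary. *Vertical* means along a geodesic running straight out a cusp. We take the identification to be vertical near infinity.

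Let 𝒞 be the set of graphs ambient isotopic to the 1-skeleton whose rays are eventually vertical. Isotopies carry the cell structure along. Give the compact edges weight k+1 and the rays weight 1. Set

E(Θ) = lim_{t→∞} [ weighted length of Θ ∩ {b ≤ t} − kt ].

The union of the compact edges is connected and carries π₁X, so it meets {b = 0}. If its length is ℓ, every ray therefore starts at height at most ℓ. Hence

E(Θ) ≥ (k+1)ℓ − kℓ = ℓ.  (1)

Let E₀ be the infimum of E on 𝒞.

**Lemma 3.1.** Suppose Σ = {b = t}, with t > 0, misses the compact edges of Θ ∈ 𝒞 and crosses each ray exactly once. Then the cell structure can be made vertical above Σ without changing Θ below Σ.

*Proof.* A sphere missing the compact edges bounds a ball missing them, so it meets each ray an even number of times. Since Σ is incompressible and meets each ray once, it follows that Σ∖Θ is incompressible in X∖Θ.

Innermost disc moves in X∖Θ now remove all circles of intersection with the 2-cells. This leaves one arc across each strip, and one triangle in each 3-cell σ × [0,∞). So Σ is isotopic to ∂M × {1} by an isotopy preserving Θ. The region above it is thus a product in which the rays are fibres. ∎

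A *net* N is an embedded graph in X consisting of finitely many geodesic segments and vertical rays. We use the following coordinates near it.

Near each vertex, r is the distance to the vertex, rescaled so that the balls {r ≤ 4} are small and disjoint. Around each edge we take a thin tube with cylindrical coordinates (z, ρ, ϑ), where ρ ≤ 4. Inside the balls, the z-lines are radii and (ρ, ϑ) are rescaled polar coordinates on the sphere of directions. High in the cusps, z = b and the z-lines are vertical. We take the tubes so thin that g is within a factor 2 of a metric dz² + w(z)²(dρ² + ρ²dϑ²).

Put U = {r ≤ 1} ∪ {ρ ≤ 1}. Choose a smooth function φ that vanishes on [0,1], has positive derivative on (1,∞), is convex on [1,2], and is the identity on [3,∞).

The *collapse* c: X → X applies φ to both r and ρ. It maps U onto N and maps X∖U diffeomorphically onto X∖N. The preimage of a vertex is a ball, and the preimage of any other point of N is a disc.

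For 0 < s ≤ 1, use (1−s)φ + s·id in place of φ, and phase out the change of ρ inside {r < 1}. This gives diffeomorphisms c_s isotopic to the identity, with c_s → c in C¹ as s → 0.

A graph is *carried* by N if it lies in {r < ½} ∪ {ρ < ½} and is a union of z-lines outside {r < ½}. We call these lines *strands*.

**Proposition 3.2.** Some Θ ∈ 𝒞 is carried by a net and satisfies E(c_sΘ) → E₀ as s → 0.

*Proof.* Take Θ_j ∈ 𝒞 with E(Θ_j) → E₀.

*Step 1: the cusps.* By (1), the compact edges stay below a fixed height t₀. Every higher level meets every ray. If almost every level between t₀ and t₁ met Θ_j more than k times, we would have E(Θ_j) ≥ t₁ − t₀ − kt₀. So for a fixed large t₁, each Θ_j has a level below t₁ as in Lemma 3.1.

Making the rays vertical above that level does not increase E. We may thus assume that all Θ_j are vertical above t₁. Pass to a subsequence so that the weighted length measures μ_j converge weakly to a measure μ, and Θ_j converges to a closed set Z in the local Hausdorff sense.

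*Step 2: near any point x, the set Z lies in finitely many geodesic segments.* (Compare [AA].) Write B_u for the ball of small radius u about x. Let n_j(u) be the weighted number of points of Θ_j ∩ ∂B_u. Put n(u) = liminf n_j(u) and I(u) = ∫₀ᵘ n.

A radial isotopy shrinks almost all of Θ_j ∩ B_u towards x, leaving weighted length arbitrarily close to u·n_j(u). Since the sequence is minimising, μ_j(B_u) ≤ u·n_j(u) + o(1). The coarea formula gives ∫₀ᵘ n_j ≤ μ_j(B_u). By Fatou's lemma, for almost every u,

I(u) ≤ μ(B_u) ≤ u·n(u).  (2)

So I(u)/u is nondecreasing and has a finite limit θ at 0. If I(u)/u > ⌊θ⌋ for all u, then (2) gives n ≥ ⌊θ⌋ + 1 almost everywhere, which contradicts the definition of θ. Hence, on some interval (0, u₀], we have n = θ almost everywhere and μ(B_u) = θu.

After slightly decreasing u₀, it follows that n_j → θ in L¹(0, u₀), and that

μ_j(B_{u₀}) − ∫₀^{u₀} n_j → 0.  (3)

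Along a further subsequence, for almost every u we have n_j(u) = θ for all large j. Take two such radii. In the shell between them, Θ_j has at most 2θ components, since each component meets the boundary of the shell. By (3) and Cauchy–Schwarz, the angular length of Θ_j in the shell tends to zero. So Z meets the open shell in at most 2θ radii.

This bound is independent of the inner radius, which proves the claim. By compactness and Step 1, Z lies in a net N.

*Step 3: carrying.* Take a neighbourhood of N made of η-balls and very thin tubes, the tubes being foliated by discs orthogonal to the edges. For large j it contains Θ_j. (Along the rays, use vertical tubes; there Θ_j is already a product.)

For each compact edge e, choose a transverse disc meeting Θ_j in the least weight m_e. The weighted length of Θ_j in that tube is at least m_e(length(e) − 2η). Stretch a product neighbourhood of the disc over the whole tube, pushing everything else into the balls. The result is a carried graph with weight m_e over e.

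Let η → 0 and j → ∞. The integers m_e are bounded, so they are constant along a subsequence. For a carried graph Θ with these weights, the length estimate gives lim E(c_sΘ) ≤ E₀. The reverse inequality holds by definition. Finally, delete the parts of N over which Θ does not pass. ∎

## 4. The complement of a tight graph

Fix Θ and N as in Proposition 3.2. Let ν ⊂ {r < ½} ∪ {ρ < ½} be a thin regular neighbourhood of Θ that is a product along the strands. Arrange that c is constant on the lines of the retraction ν → Θ, and that each cell meets ν in a union of such lines. Put W = X ∖ int ν.

Using Lemma 3.1, make the cell structure vertical high in the cusps. For large t, the manifold M_t = {b ≤ t} then has the cell structure T⁺. Put W_t = W ∩ M_t. In the closed case, M_t = X.

**In §§4–5, lengths and areas in X are measured with the semidefinite metric c\*g**, except in the functional E. A path in a 3-cell τ can be pushed into the ball τ ∩ W without changing its image under c. We do this without further comment.

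**Proposition 4.1.** Let τ be a 3-cell of M_t.

(i) Each edge of τ that lies in Θ is a shortest path in τ.

(ii) Suppose a loop in τ consists of j ∈ {2,3} subarcs of such edges, together with other paths of total length λ ≤ 1. Then it bounds a Lipschitz disc in W_t of area at most C(j − 2 + λ) + ε, for any ε > 0.

Both statements persist under isotopies of the cell structure that fix ν and ∂M_t.

The proof occupies the rest of this section.

**Lemma 4.2.** Let L be a piecewise spherical 2-complex with finitely many shapes, with a map to S² that is isometric on each triangle. Suppose the link of every point is a 1-manifold immersed in the corresponding circle of directions. Suppose also that every simple closed polygon in L of length less than 2π bounds a finite mod 2 chain lying over an open hemisphere. Then L is CAT(1).

*Proof.* Closed components of links cover a circle, so they have length at least 2π. By [BH, II.5.4 and II.5.6], it suffices to show that no simple closed polygon γ of length less than 2π is a local geodesic.

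Subdivide so that the chain bounded by γ is simplicial. Let x be a point of its support whose image is farthest from the centre of the hemisphere. Caps of radius less than π/2 are strictly convex. So the directions at x that point into the support map into an open semicircle.

These directions therefore form a nonempty union of arcs, each of length less than π. The endpoints of the arcs are directions of γ. Hence x ∈ γ, and γ has angle less than π at x. ∎

Let v be a vertex of N. Put B = c⁻¹(v) and S = ∂B. Applying φ to ρ gives a map c_v from S to the unit tangent sphere at v. It collapses one disc for each edge of N at v.

**Lemma 4.3.** Let γ be a loop in S ∩ W that is null-homotopic in B ∩ W. Suppose c_vγ has length less than 2π and lies in an open hemisphere H. Then γ is null-homotopic in c_v⁻¹(H) ∩ W.

*Proof.* Suppose not. Choose κ > 0 with length(c_vγ) < 2π − 4κ. Choose a closed cap H₀ ⊂ H containing c_vγ in its interior.

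Apply c_s for small s. The ball c_sB is tiny, and c_sΘ is radial between c_sS and a sphere of fixed hyperbolic radius r₀ about v. Identify c_sS with the unit sphere. Then c_sγ has length less than 2π − 4κ, and is essential in H₀ ∖ c_sΘ.

By (LT) there is a disc D ⊂ c_sB missing c_sΘ, whose boundary is a simple polygon of length less than 2π − 4κ that is essential in H₀ ∖ c_sΘ. This polygon bounds a disc Ω ⊂ H₀ containing points p₁, …, p_l of c_sΘ, with l ≥ 1. Let B′ be the ball bounded by D ∪ Ω.

By Lemma 4.2, Ω is CAT(1) in its path metric. The majorization (R) of ∂Ω is onto Ω, since it has degree one. So there is a point u ∈ Ω whose distance in Ω from each p_i is less than π/2 − κ. The shortest paths from u to the p_i form a tree. Perturb them to arcs in Ω that meet only at u and satisfy the same length bound.

Consider the ball formed by B′ and the radial shell over Ω out to radius r₀. It meets c_sΘ only in c_sΘ ∩ B′ and the l radial segments. We perform an isotopy inside this ball.

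First shrink B′ along the chosen arcs to a tiny ball on the radius through u. The i-th segment now lies in the cone over the i-th arc. This cone is intrinsically a hyperbolic sector of angle less than π/2 − κ. Move the tiny ball out along the radius through u by a fixed small distance, and straighten each segment in its sector.

By the law of cosines, each segment now has length at most r₀ − η, where η > 0 depends only on r₀ and κ. Its previous length was r₀ − o(1) as s → 0. We obtain a graph in 𝒞 with E ≤ E₀ − η + o(1), a contradiction. ∎

### The CAT(−1) space

Lift N, W and c to H³. Let P be a compact convex polyhedron whose boundary is in general position with respect to N. Put W_P = W ∩ c⁻¹(P). Every null-homotopic loop in W lifts to a null-homotopic loop in some W_P.

Triangulate P geodesically with N ∩ P as a subcomplex. Over each open simplex σ, the map W_P → P is a product with connected fibre. The fibre is a point, a disc with holes, or one of the spaces B ∩ W. The preimage of the open star of σ deformation retracts to this fibre.

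The fundamental groups of these preimages form a complex of groups over P. Indeed, the only inclusions whose injectivity is in question send a holed disc into B ∩ W. They are injective by Lemma 4.3, applied to loops for which c_vγ is constant. By van Kampen's theorem, the fundamental group of the complex of groups is π₁W_P.

We check the link condition. At a vertex v of N, let Ŝ be the preimage of S ∩ W in the universal cover of B ∩ W. The link L in the local development is obtained from Ŝ by collapsing each component of each fibre of Ŝ → S². Links of points in L cover circles of directions.

A simple closed polygon in L of length less than 2π lies over an open hemisphere H. Lift it to a loop in Ŝ by inserting paths in the collapsed fibres. The projection of this loop to S is null-homotopic in B ∩ W. By Lemma 4.3 it is null-homotopic over H. Lifting this null-homotopy shows that the polygon bounds a finite chain in L over H. So L is CAT(1), by Lemma 4.2.

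The same argument applies at the other vertices of the triangulation, including those on ∂P. There the conclusion of Lemma 4.3 is automatic. The directions in H that point into P form a convex set containing at most one direction of N. The surface over this set is a disc or a holed disc, and its fundamental group injects into the local group.

By (BH), the local groups inject into π₁W_P and the development Y is CAT(−1). Concretely, Y is obtained from the universal cover W̃_P by collapsing each component of each fibre of W̃_P → P. Write q: W̃_P → Y for the quotient map. It has three properties:

- It preserves lengths of paths, since Y → P does.
- It is a homeomorphism away from the part of Y lying over N.
- The preimage of every open star is connected and simply connected, since the local groups inject.

The space Y does not change when the triangulation of P is subdivided.

### Proof of Proposition 4.1

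(i) Let e be a path in ∂ν running monotonically along an edge of Θ. We claim that a lift of e maps to a geodesic in Y. It suffices to show that its angle over each vertex v of N is at least π.

Suppose the angle is smaller. Then the corresponding arc of e in B is homotopic in B ∩ W, relative to its ends, to a path α ⊂ S ∩ W with length(c_vα) < π. Let m, m′ be the meridians of the strands at the two ends of α.

With suitable orientations, the loop mαm′α⁻¹ is null-homotopic in B ∩ W. Its image under c_v has length less than 2π, so it lies in an open hemisphere H. But the loop is nonzero in H₁(c_v⁻¹(H) ∩ W), because m and m′ surround different holes of this holed disc. This contradicts Lemma 4.3 and proves the claim.

Since τ ∩ W is simply connected, it lifts to W̃_P for large P. Statement (i) follows.

(ii) Lift the loop to a loop γ in some W̃_P. Apply (R) to qγ, obtaining a convex region Δ ⊂ H². By the claim in (i), the j edge subarcs correspond to geodesic segments of ∂Δ.

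In H², a cone over a path of length λ has area at most λ. Cone Δ from the final endpoint of one geodesic segment. That segment contributes nothing. The next one contributes a triangle with a side of length at most λ, so area at most λ. A third contributes at most π, and the other paths contribute at most λ. Thus

area(Δ) ≤ (j − 2)π + 2λ.

In particular, every point of Δ is within distance 2 of ∂Δ. After reparametrising near the boundary, we have a Lipschitz disc f: D → Y with boundary qγ and area at most area(Δ).

It remains to transfer f to W. Let h_u be a flow that decreases r near r = 1 and decreases ρ near ρ = 1. Support these motions where the respective coordinate lies in (¾, 2), and phase out the second inside {r < 1}. The flow preserves W, and h_u(U) ⊂ int U for u > 0. Since φ and φ′ are nondecreasing on [0,2], we have h_u\*c\*g ≤ C·c\*g for small u.

Fix such a u > 0 and subdivide P very finely. Triangulate D so that each triangle maps into a chosen open vertex star of Y. To each simplex of D assign the intersection of the stars chosen for the triangles containing it, taking the component that contains its image. This is an open star, and faces receive smaller stars.

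The preimages of these stars under q are simply connected. So we can construct a map f′: D → W̃_P, skeleton by skeleton, taking each simplex into the preimage of its star. We take f′ = γ on ∂D, and f′ = q⁻¹f on each triangle whose image avoids the part of Y over N.

Project f′ to W. If the subdivision was fine enough, h_u f′ sends all the other triangles into int U. There we may smooth it, and it has zero area. So h_u f′ has area at most C·area(f). The annulus traced by γ under the flow has area tending to zero with u.

The resulting disc has height at most t + 3. Retracting it vertically into W_t multiplies its area by at most e⁶. This proves (ii).

About τ we used only its form in ν and the simple connectivity of τ ∩ W. This gives the last assertion of the proposition. ∎

## 5. Faces with small windows

Let 0 < δ ≤ 1/10, to be chosen later. Take t so large that every triangle of ∂M_t has perimeter less than δ and area less than δ.

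We treat a prism as a tetrahedron in which one vertex is replaced by such a tiny triangle. This introduces errors of at most 2δ in the distance estimates below, for which we leave room. A *face* means a 2-cell not contained in ∂M_t.

The faces meet the handlebody W_t in disjoint discs. By Proposition 4.1(ii), the boundary of each bounds a singular disc of area at most C. By (MY), these curves bound disjoint embedded discs, each with area within δ of the infimum for its boundary. Since W_t is irreducible, an isotopy fixing ∂W_t takes the old discs to the new ones. Perform this isotopy.

Now area(∂τ) ≤ A₀ for every 3-cell τ, where A₀ ≥ 1 is universal. Put R = A₀/δ.

**Lemma 5.1.** Each face contains three disjoint arcs of length at most δ that cut off its three corners. Each corner has area at most Cδ. The remaining hexagon, called the *window*, has perimeter at most CR.

*Proof.* Label the vertices 1, 2, 3, and write ℓ_{ij} for the edge lengths. Put x₁ = (ℓ₁₂ + ℓ₁₃ − ℓ₂₃)/2, and define x₂, x₃ similarly.

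If x₁ ≤ 4R, cut off vertex 1 by a short arc very close to it.

Otherwise, let I and I′ be the subarcs of edges 12 and 13 at distances between x₁ − 3R and x₁ − R from vertex 1. By Proposition 4.1(i) and the triangle inequality, edge 23 has distance at least x₁ − 2δ from vertex 1. So the two boundary arcs complementary to I ∪ I′ are more than R apart. By (B), an arc of length at most A₀/R = δ joins I to I′. Use this arc.

An arc of the second kind is disjoint from the other two arcs, since their endpoints on a common edge are at least R/2 apart. Arcs of the first kind can be chosen disjoint. The side of the window on edge 12 lies within 5R of the point at distance x₁ from vertex 1, and similarly on the other edges. This bounds the perimeter.

By Proposition 4.1(ii) with j = 2, the boundary of a corner bounds a disc of area at most Cδ. Substitute this disc for the corner. Since the face has area within δ of the infimum, the corner has area at most Cδ + δ. ∎

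Label the vertices of a 3-cell τ so that the sums

s₁ = ℓ₁₂ + ℓ₃₄,  s₂ = ℓ₁₃ + ℓ₂₄,  s₃ = ℓ₁₄ + ℓ₂₃

satisfy s₁ ≤ s₂ ≤ s₃. Call τ *long* if s₃ − s₁ > 4R. Its *equator* is the edge loop 1–3–2–4–1. In a prism, the equator also includes one edge of the tiny triangle.

**Lemma 5.2.** The windows of faces 123 and 124 are joined by a subarc of edge 12 of length at most CR. Likewise, those of faces 134 and 234 are joined along edge 34.

If τ is not long, the windows of 123 and 134 are joined in the same way along edge 13. If τ is long, its equator bounds a singular disc in W_t of area at most Cδ.

*Proof.* By Proposition 4.1(i) and the triangle inequality, edges 12 and 34 are at least (s₃ − s₁)/2 − 2δ apart. Similarly, edges 13 and 24 are at least (s₃ − s₂)/2 − 2δ apart. Apply (B) to a disc in ∂τ bounded by these four edges. This gives s₃ − s₂ ≤ C.

In Lemma 5.1, each side of a window was located near a specified point of its edge. For the two faces adjacent to edge 12, these points differ by (s₃ − s₂)/2. The same holds on edge 34. On edge 13 they differ by (s₃ − s₁)/2. This gives the connecting subarcs.

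Suppose τ is long. Apply the coarea formula on ∂τ to a smoothing of the distance from edge 12, using values between R/2 and 3R/2. We obtain a closed curve of length at most 2δ that separates edge 12 from edge 34. It crosses each of the edges 13, 32, 24 and 41.

Choose one crossing point on each of these edges, and join it along the curve to a common base point. This divides the equator into four loops. Each consists of two edge subarcs and other paths of total length at most 5δ. Apply Proposition 4.1(ii) to each loop. ∎

Let Λ be the union of all window boundaries and all the connecting subarcs of Lemma 5.2.

Now apply c_s to the whole configuration, with s small, and keep the same notation. Since c_s → c in C¹, the following estimates hold **in the hyperbolic metric**:

- The faces have total area O(n), and Λ has length O(n/δ).
- The corners and the singular discs spanning the long equators have total area O(nδ).
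- The neighbourhood ν lies as close to N as we wish.

## 6. Proof of Theorem 3

### The graph Γ

Fix a small universal Margulis constant. Let X₀, the *thick part*, be X with its cusps and its Margulis tubes of radius at least 1 removed. The remaining tubes have core length bounded below, so X₀ is a manifold with boundary of uniformly bounded geometry.

Such a manifold has a smooth triangulation G whose simplices are uniformly bilipschitz to standard simplices [Bo]. (For hyperbolic thick parts the construction goes back to Jørgensen and Thurston.) The number of simplices is O(vol X), and vol X = O(n) by straightening [Th, Chapter 6].

We take t large enough that M_t contains the 1-neighbourhood of X₀, and identify M_t with M. The closed complementary regions of G² are tetrahedra, solid tori, and collars of boundary tori. Each is irreducible and π₁-injective in M. Both Γ and G² are connected, and neither lies in a ball.

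**Lemma 6.1.** There is a cell structure 𝒵, obtained from T⁺ by dividing some 3-cells in two, and an isotopy of G making it transverse to 𝒵, such that:

(P1) Γ meets the 2-skeleton 𝒵² only in the interiors of windows.

(P2) |Γ ∩ 𝒵²| + |G² ∩ Λ| ≤ m, where m = O(n²).

Moreover, for each 3-cell β of 𝒵 there is a connected graph Λ_β ⊂ Λ ∩ ∂β, of bounded combinatorial size, that contains the boundaries of all windows of β.

*Proof.* We first perturb G at random, as in the Federer–Fleming averaging argument.

Cover X₀ by balls of a small fixed radius whose doubles have bounded overlap. For each ball choose three vector fields that are orthonormal on it, supported in its double, and have uniformly bounded derivatives. Call these fields v_i. Put

ψ_u(x) = exp_x(Σ u_i v_i(x)),

where the u_i are independent and uniform in a small fixed interval about 0. Each ψ_u is a diffeomorphism isotopic to the identity.

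For x in one of the balls, freeze all parameters except the three belonging to that ball. The equation ψ_u(x) = y then determines those three as a uniformly locally Lipschitz function of (x, y), wherever it is solvable. The length of Γ and the area of G² are uniformly locally bounded. So the area formula gives

𝔼 |ψ_u(Γ) ∩ F| ≤ C·area(F),  𝔼 |ψ_u(G²) ∩ α| ≤ C·length(α)

for every Lipschitz surface F and curve α. Almost surely, ψ_u(G) is transverse to the cells and ψ_u(Γ) misses N.

Take δ = 1/(C′n) with C′ large, and take s small in §5. By Markov's inequality, some perturbation has the following properties. The graph Γ misses ν, the corners and the singular discs. It meets the faces O(n) times, and G² meets Λ at most O(n²) times. In particular, each long equator is null-homotopic in W_t∖Γ.

Next we make the punctured faces incompressible in W_t∖Γ. Suppose there is a compressing disc for their union. Since the corners miss Γ, we may take its boundary to lie in the interior of a window. Together with a subdisc of the window, it bounds a ball in a 3-cell. Push the contents of this ball through the window.

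This isotopy of G reduces the number of punctures. It is supported in int W_t, away from Λ and the corners. So it preserves all the properties above, with the singular discs carried along. Repeat until no compressing disc remains.

Now (τ ∩ W)∖Γ is π₁-injective in W_t∖Γ for every 3-cell τ. By Dehn's lemma, the equator of each long τ bounds an embedded disc in τ∖Γ. Add these discs to obtain 𝒵. Lemma 5.2 provides the graphs Λ_β. ∎

### Discarding the discs that miss Γ

We have no bound on the number of intersections of G² with the edges of 𝒵. Nor have we yet controlled the knotting of Γ inside the 3-cells. The next lemma deals with both points.

Among all transverse positions of G satisfying (P1) and (P2), choose one that minimises the number of components of G² ∩ 𝒵². For a 3-cell β, let K_β be the union of the components of G² ∩ β that meet Γ.

**Lemma 6.2.** Every component of G² ∩ β has connected intersection with ∂β. Cutting β along K_β yields a union of balls.

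*Proof.* We may assume that β meets G². Let β⁻ be β with a thin boundary collar removed, in which G² is a product. Cut β⁻ along a maximal family of disjoint proper discs that miss G², subject to the condition that every resulting ball meets G². Let β′ be one of these balls. Each component of G² ∩ β′ meets ∂β′, since G² is connected and does not lie in a ball.

We claim that for each complementary region V of G², the surface ∂β′ ∩ V consists of discs.

Suppose not. Every loop in this surface is null-homotopic in M, hence in V. By the loop theorem there is a compressing disc D ⊂ int V whose interior misses ∂β′. Both discs bounded by ∂D in ∂β′ meet G².

If D ⊂ β′, isotope ∂D off the cutting discs. Adding D to the family then contradicts maximality.

So D lies outside β′. Since M is irreducible, there is a disc D′ ⊂ ∂β′ such that D ∪ D′ bounds a ball B′ whose interior misses β′. Push the contents of β′ ∪ B′ into β′. This can be done by an isotopy supported in β′ ∪ B′ and a thin collar of D that misses G².

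Since β′ misses 𝒵², the effect on G² ∩ 𝒵² is to delete the components lying in B′. At least one component is deleted. To see this, start at a point of D′ ∩ G² and follow its collar line to ∂β. The line lies in G², enters B′, and can cross neither D nor D′. Conditions (P1) and (P2) persist, so this contradicts minimality. The claim follows.

All complementary regions of G² ∩ ∂β′ in the sphere ∂β′ are therefore discs. Hence G² ∩ ∂β′ is connected, and so is G² ∩ β′. This proves the first assertion. It also shows that a component of G² ∩ β that misses Γ is a disc, being a planar surface with connected boundary.

A component of β′ ∩ V is obtained by cutting V along discs. So it is irreducible and π₁-injective in V, hence in M. It lies in a ball, so it is simply connected and is itself a ball.

The pieces of β cut along K_β are obtained by gluing these balls along the cutting discs and along the disc components of G² ∩ β that miss Γ. Each such disc separates β, so the gluing pattern is a forest. The pieces are therefore balls. ∎

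### The triangulation

The vertices and edges of K_β come from three sources: the vertices of Γ, the arcs of Γ ∩ β, and the graph J_β = K_β ∩ ∂β. By Lemma 6.2, each component of J_β contains a point of Γ. By (P2), these strata are therefore polynomial in number.

The 2-dimensional strata of K_β are planar surfaces bounded by these edges. So K_β has polynomial combinatorial complexity.

The graph J_β crosses Λ_β at most m times. The complement in ∂β of Λ_β and the windows is a union of open discs, because Λ_β is connected. These discs miss Γ and meet J_β in O(m) disjoint arcs. Isotope K_β in a collar of these discs so that each arc crosses the 1-skeleton of β a bounded number of times. Do this separately for each β. Nothing moves near Γ or in the windows.

On a window, the graphs coming from its two sides are both subgraphs of its intersection with G². So their union has polynomial complexity. On a corner or an equatorial disc, we have two families of disjoint arcs. A further isotopy fixing their endpoints makes any two of these arcs cross at most once.

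Thus the 2-complex 𝒵² ∪ ⋃K_β has polynomial complexity. It contains a neighbourhood of Γ in G², and it cuts M into balls. Triangulate it, cone off the balls, and subdivide barycentrically twice. This proves Theorem 3. ∎

## 7. The certificate

We use three further results.

- Recognising triangulated handlebodies, including the 3-ball, is in NP [I].
- Deciding whether a curve in the boundary of a triangulated 3-manifold is null-homotopic in the manifold is in NP [CLMP, Theorem 1].
- If a knot in a solid torus does not lie in a ball and has a nontrivial surgery yielding a solid torus, then it is a 0- or 1-bridge braid [Ga]. In particular, if its winding number is one, it is the core.

A *realisation* of a regular cell complex in a triangulation assigns to each cell a subcomplex that is a ball of the same dimension. These balls must have disjoint interiors. The boundary of each must be the union of the balls assigned to the proper faces of its cell. By coning cell by cell, a realisation determines an embedding. Being a realisation can be certified in NP.

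The verifier first checks that ∂M and ∂M′ are unions of tori, possibly empty. The certificate consists of the following data, together with the relevant NP certificates.

1. Triangulations T₁ and T₁′, and realisations of T⁺ and T′⁺ that fill them. These identify |T₁| with M and |T₁′| with M′.

2. A regular cell complex A that is a 3-manifold, with realisations in the interiors of both T₁ and T₁′. Let Q and Q′ be the closures of the two complements.

3. Disjoint cellular simple closed curves in ∂A, each null-homotopic in both Q and Q′. They must cut ∂A into *patches* of genus zero or one.

4. Two essential simplicial simple closed curves of different slopes on each torus of ∂M. Filling Q along all the first curves must give a handlebody, and so must filling it along all the second curves. The same data are given for M′ and Q′.

5. An injective assignment of a genus one patch Σ(Z) to each torus Z of ∂M. The groups H₁(Z) and H₁(Σ(Z)) must have the same image in H₁(Q), and this image must have rank two. The same data are given for M′.

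Finally, the verifier checks that

ker(H₁(∂A) → H₁(Q)) = ker(H₁(∂A) → H₁(Q′)).  (4)

The fillings in item 4 have polynomial size: cone off the curve, cone off the resulting sphere, and subdivide. The homological conditions are checked by integer linear algebra. So verification takes polynomial time.

**Soundness.** By Dehn's lemma, the curves in item 3 bound disjoint discs in Q. Cut Q along these discs. After either filling in item 4, every piece becomes a handlebody, and so has connected boundary. Hence there is exactly one piece Q_Σ for each patch Σ.

The group H₁(Q) is the direct sum of the groups H₁(Q_Σ) and a free abelian group. By item 5, each torus Z therefore lies in Q_{Σ(Z)}, and no piece contains two such tori.

A piece containing no such torus is a ball or a solid torus. A piece containing Z is the exterior of a knot in a solid torus, and by item 4 this knot has a nontrivial solid torus surgery. By item 5, its winding number is one. So the piece is T² × I.

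The same holds for Q′. For a patch Σ of genus one, cap off its boundary to obtain a torus. By (4), the maps from the first homology of this torus to H₁(Q_Σ) and to H₁(Q′_Σ) have the same kernel. So the two pieces are either both products, or both solid tori with the same meridian.

The identification of the two copies of A now extends over the discs, and then over every piece. Thus M is homeomorphic to M′.

**Completeness.** Let f: M → M′ be a homeomorphism of hyperbolic manifolds. Apply Theorem 3 to T and to T′, using G in M and f(G) in M′.

After a bounded number of barycentric subdivisions, take a regular neighbourhood A of Γ in each triangulation. Divide it along G² and along one meridian disc for each edge of Γ. This gives a regular cell structure on A. By uniqueness of regular neighbourhoods, this structure depends only on G, so it is the same on both sides. For item 3, use the curves ∂A ∩ G².

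The discs G² ∩ Q cut Q into balls, solid tori, and one copy of T² × I for each boundary torus. Hence every Dehn filling of Q along ∂M is a handlebody, and items 3–5 can all be supplied. The curves in item 4 exist because the simple cycles in the 1-skeleton of a torus generate its first homology.

The identification of the two copies of A extends to a homeomorphism homotopic to f as a map of pairs. So (4) holds. All the data have polynomial size. This proves Theorem 1. ∎

**Proof of Corollary 2.** From a link diagram one constructs, in polynomial time, an oriented triangulation of the link exterior with marked meridians [HLP]. Two links are isotopic exactly when some orientation-preserving homeomorphism of their exteriors takes meridians to meridians.

The verifier can check both conditions for the homeomorphism constructed in the soundness proof. Its effect on orientation is read from one 3-cell of A. Its effect on H₁(Z) is computed through the patch Σ(Z). In the completeness proof, both effects agree with those of the given f. This proves the statement for links.

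For the deterministic bounds, try all certificates up to the polynomial size bound. If one input is hyperbolic and the two inputs are equivalent, then both are hyperbolic, so an accepting certificate will be found. ∎
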